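\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Weak closure of extremal hypersurfaces]{Weak closure of the time-like extremal hypersurfaces in Minkowski spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the weak limits of Lipschitz time-like extremal hypersurfaces of dimension $1+n$, for every $n\ge2$. The limiting stress tensor is conserved and has the form
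$$\tau=c\,g^{-1}-R,\qquad R\ge0,\quad \tr R=0,\quad 1\le c\le 1+\rho,$$
where $\rho$ is the rest energy of $R$. Conversely, every smooth conserved tensor satisfying the strict inequalities is such a limit, if the second fundamental form has rank at least three almost everywhere. So, unlike strings, oscillating membranes have no equation of state, and their limits satisfy no differential equation. It also follows that weak solutions conserving energy and momentum are non-unique near every smooth periodic solution, and that closed membranes can exist for all time.
\end{abstract}
\maketitle

\section*{Introduction}

Let $d=n+1$, and let $\eta=(-1,1,\ldots,1)$ be the metric of the Minkowski space $\R^{1+d}$. A time-like hypersurface $X$, with induced metric $g$, is extremal if
\begin{equation}\label{NG}
\partial_i\big(\sqrt{-\det g}\;g^{ij}\partial_jX^M\big)=0,\qquad M=0,\ldots,d,
\end{equation}
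where repeated indices are summed from $0$ to $n$. These are the conservation laws of energy and momentum of a relativistic membrane. A locally bi-Lipschitz embedding $X$ will be called a \emph{weak solution} if its tangent planes are almost everywhere time-like, its unit normal is locally bounded, and all $n+2$ equations \eqref{NG} hold in the sense of distributions.

A sequence of solutions with faster and faster oscillations may converge to a hypersurface which is not extremal, because the oscillations leave a stress behind. The closure problem is to find which hypersurfaces and which stresses arise in this way. For strings ($n=1$) it goes back to Neu \cite{Ne}, Carter \cite{Ca} and Vilenkin \cite{Vi}. It was solved by Brenier \cite{Br2} for graphs and by Bellettini, Hoppe, Novaga and Orlandi \cite{BHNO} for closed strings, using the reduction of \eqref{NG} to the linear wave equation. For $n\ge2$ there is no such reduction. The Lorentzian varifolds of \cite{BNO} give a setting for the limits, but we know of no description of those which are attained.

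Let $\Sigma$ be a smooth embedded time-like hypersurface, with unit normal $\nu$, metric $g$, area element $d\mathcal A$ and second fundamental form $\II$. Let $\tau$ be a field of symmetric contravariant tensors of $\R^{1+d}$ along $\Sigma$. We say that $(\Sigma,\tau)$ is a \emph{weak limit} if there are weak solutions
$$X_k(y)=y+w_k(y)\nu(y),\qquad y\in\Sigma,$$
such that, locally on $\Sigma$, the functions $w_k$ tend to $0$ uniformly, their gradients and the unit normals $\nu_k$ are uniformly bounded, and $g_k^{-1}d\mathcal A_k\rightharpoonup\tau\,d\mathcal A$. Here $g_k^{-1}=\eta^{-1}-\nu_k\otimes\nu_k$. When $\tau$ is tangent to $\Sigma$, we set
\begin{equation}\label{dec}
c=\frac{\tr\tau}{d},\qquad R=c\,g^{-1}-\tau,\qquad \rho=\inf_{g(e,e)=-1}R(e,e),
\end{equation}
where $g$ is used to take traces and to lower indices. Our main result is the following.

\begin{theorem}\label{main}
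Let $n\ge2$.

{\rm(i)} If $(\Sigma,\tau)$ is a weak limit, then $\tau$ is tangent to $\Sigma$ and
\begin{gather}
\dv_g\tau=0,\qquad \tau:\II=0,\label{bal}\\
R\ge0,\qquad 1\le c\le1+\rho\qquad\text{almost everywhere.}\label{hull}
\end{gather}

{\rm(ii)} Conversely, let $\tau$ be a smooth tangent tensor satisfying \eqref{bal} and
\begin{equation}\label{strict}
R>0,\qquad 1<c<1+\rho .
\end{equation}
If $\rank\II\ge3$ almost everywhere, then $(\Sigma,\tau)$ is a weak limit.
\end{theorem}

No smallness is assumed, and $\Sigma$ may be global in time. The rank condition is generic. It is not needed for a constant tensor on a bounded piece of a hyperplane (Proposition \ref{flat}), so the constraints \eqref{hull} are optimal. We stress that the approximating solutions are only Lipschitz. We do not determine the closure of the smooth ones.

Physically, $-\tau$ is the energy-momentum tensor of a membrane of tension $c$ carrying radiation of rest energy $\rho$. For $n=1$, the div-curl lemma imposes the further relation $(c+\rho)(c-\rho)=1$, which is the equation of state of \cite{Ca,Vi}. For $n\ge2$ no relation survives, since \eqref{strict} defines an open set. Brenier \cite{Br1} proposed to regard the augmented Born--Infeld system as a weak completion of the original one, and M\"uller and Palombaro \cite{MP} justified this at the level of initial data. Duan \cite{Du} constructed the corresponding symmetric hyperbolic augmentation of \eqref{NG} in all dimensions. Our results show that for $n\ge2$ the limiting fluxes are not functions of the conserved densities. Therefore no closed system in these variables governs all weak limits. In fact, the limiting hypersurfaces are locally subject only to an inequality.

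\begin{theorem}\label{noeq}
Let $n\ge2$ and $y\in\Sigma$. If, at $y$, $\rank\II\ge3$ and $(\tr\II)\,\II(\ell,\ell)>0$ for some null vector $\ell$, then a neighborhood of $y$ is a weak limit for a suitable $\tau$. If, at $y$, $(\tr\II)\,\II(\ell,\ell)<0$ for all null $\ell\neq0$, then no neighborhood of $y$ is a weak limit.
\end{theorem}

The construction also has consequences for the Cauchy problem. We state the first one for spatially periodic graphs $X=(x,\phi(x))$, with $x^0=t$.

\begin{theorem}\label{nonu}
Let $n\ge2$, $0<t_0<t_1$ and $\eps>0$. Let $\bar\phi$ be a smooth time-like solution on $[0,t_1]\times\mathbb T^n$. Then there are infinitely many weak solutions on $(0,t_1)\times\mathbb T^n$ which are $\eps$-close to $\bar\phi$ in $W^{1,\infty}$ and which coincide with one another for $t<t_0$. If $\bar\phi=0$, they can be taken global in time.
\end{theorem}

These solutions satisfy all the conservation laws of the augmented system of \cite{Du}, including the one for its strictly convex entropy, which on the constraint manifold is half the energy. So the entropy condition does not give uniqueness, even at small amplitude. The next result is in contrast with the fact that smooth closed strings in $\R^{1+2}$ always become singular \cite{NT}.

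\begin{theorem}\label{eternal}
For $n\ge2$ there are embedded time-periodic weak solutions which are normal graphs, of arbitrarily small height, over the static sphere $\R\times\mathbb S^n$.
\end{theorem}

We prove Theorem \ref{main}(ii) by convex integration. The lamination and Baire category framework is that of M\"uller--\v Sver\'ak \cite{MS}, Kirchheim \cite{Ki} and De Lellis--Sz\'ekelyhidi \cite{DS1,DS2}. Convex integration has been applied to elastic waves with two different speeds by Mao and Qu \cite{MQ}. The specific difficulty here is that the tangency of $\tau$ is a nonlinear constraint preserved by weak limits, so that it must hold exactly at each step. (Constraints of this type also occur in \cite{MS,FLS}.) In particular, the error made by cutting off a plane wave cannot be left to later oscillations. We absorb it at once, by a small stress acting on the curvature of the hypersurface. For this purpose we first insert an auxiliary wave, with small slope and very large curvature, which crosses the wave to be localized.

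Section 1 proves the necessary conditions. Section 2 splits each tensor satisfying \eqref{strict} into nearly extremal ones, and Section 3 realizes these splittings by exact local modifications. Section 4 completes the proof of Theorem \ref{main}, and Section 5 proves the other theorems. The auxiliary wave is constructed in Appendix A.

\section{Equations for the limit}

\subsection{Necessary conditions}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\varphi\in C_c^\infty(\Sigma)$. The function $w_k$ is the restriction to $X_k$ of the signed distance to $\Sigma$, whose gradient is $\nu$. Testing \eqref{NG} with $\varphi w_k$ and letting $k\to\infty$, we get $\tau(\cdot,\nu)=0$. Testing with $\varphi$, we get $\dv_g(\tau\,dy^M)=0$ for all $M$. The tangential and normal parts of this equation are \eqref{bal}.

Write $d\mathcal A_k=J_k\,d\mathcal A$ and $q_k=\langle\nu_k,\nu\rangle$. We orient $\nu_k$ so that $q_kJ_k=\det(I+w_k\,d\nu)$, which tends to $1$. Taking traces in $J_kg_k^{-1}\rightharpoonup\tau$, we find $J_k\rightharpoonup c$, and then
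$$J_k\,\nu_k\otimes\nu_k\rightharpoonup c\,\eta^{-1}-\tau=c\,\nu\otimes\nu+R.$$
Hence $R\ge0$ and $J_kq_k^2\rightharpoonup c$. Since $J_k(q_k-1)^2\rightharpoonup2c-2$, we have $c\ge1$.

Let $e$ be a continuous unit time-like tangent field. From $\langle\nu_k,\nu_k\rangle=1$ and $q_k>0$, we get
$$\langle\nu_k,e\rangle^2\ge\max(q_k^2-1,0)\ge q_k^2-q_k .$$
We multiply by $J_k$ and pass to the limit to obtain $R(e,e)\ge c-1$. A countable dense family of fields $e$ gives $\rho\ge c-1$.
\end{proof}

\subsection{The case of a graph}

From now on $n\ge2$. For a graph $x^d=\phi(x)$, $x\in\R^d$, with $p=\nabla\phi$, we have $g=\eta+p\otimes p$. We denote
$$L(p)=\sqrt{1+\eta^{ij}p_ip_j}=\sqrt{-\det g},\qquad \cT(p)=L\,g^{-1},\qquad T=L\,\tau .$$
Equations \eqref{bal} become
\begin{equation}\label{pair}
\partial_iT^{ij}=0,\qquad \partial_i(T^{ij}\partial_j\phi)=0,
\end{equation}
and \eqref{NG} is \eqref{pair} together with $T=\cT(\nabla\phi)$.

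A smooth solution $(\phi,T)$ of \eqref{pair}, with $T$ symmetric, is called a \emph{balanced pair}. Its second equation can be written $T:D^2\phi=0$. A \emph{modification} of the pair in an open set $\Omega$ is a balanced pair which agrees with it outside a compact subset of $\Omega$. A point is \emph{regular} if $\rank D^2\phi\ge3$ there. These notions are invariant under linear changes of $x$ and under the addition of affine functions to $\phi$.

\section{Splitting of the states}

\subsection{Admissible segments}

A \emph{state} is a pair $z=(\nu,\tau)$, where $\nu$ is a unit space-like vector and $\tau$ is a symmetric tensor tangent to $\nu^\perp$. It is \emph{strict} if \eqref{strict} holds. In given Lorentz coordinates, the states with $\nu^d>0$ are called \emph{graph states} and are written $z=(p,T)$ as above. A closed segment of graph states is \emph{admissible} if it is of one of two types, where $\xi\ne0$ is a covector and $B$ is a symmetric matrix with $B\xi=0$:
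\begin{itemize}
\item[(I)] $s\mapsto(p,T+sB)$;
\item[(II)] $s\mapsto(p+s\xi,T+sB)$, where $T(\xi,\xi)=0$ and $T+sB$ has signature $(-,+,\ldots,+)$ along the segment.
\end{itemize}

\begin{lemma}\label{cov}
An admissible segment is admissible in all Lorentz coordinates in which its points are graph states.
\end{lemma}

\begin{proof}
This is clear for type (I), where the hyperplane is fixed. For type (II), consider the conormal $N_s=dx^d-p-s\xi$ and the ambient tensor
$$\Theta_s=(T+sB)^{ij}\big(\partial_i+(p_i+s\xi_i)\partial_d\big)\otimes\big(\partial_j+(p_j+s\xi_j)\partial_d\big).$$
Since $B\xi=0$ and $T(\xi,\xi)=0$, the tensor $\Theta_s$ is affine in $s$, and $f=\Theta_s\xi$ is constant. Also $\Theta_sN_s=0$ and $\xi(f)=N_s(f)=0$.

Let $e'$ be the new vertical vector and $l(s)=N_s(e')>0$. In the new coordinates the states are represented by $(N_s,\Theta_s)/l(s)$, which again describes a segment. The conormal moves in the direction $\xi'=l(s)\xi-\xi(e')N_s$, which is independent of $s$ and vanishes on $e'$. Finally, $\Theta_s\xi'/l(s)=f$ is constant and $\xi'(f)=0$. These are the conditions $B'\xi'=0$ and $T'(\xi',\xi')=0$. The signature is unchanged.
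\end{proof}

Let $\cG\subset\cO$ be sets of graph states. Let $\cL_0=\cG$, and let $\cL_{k+1}$ be the union of $\cL_k$ and of all admissible segments contained in $\cO$ with endpoints in $\cL_k$. We set $\cL(\cG,\cO)=\bigcup_k\cL_k$, and we say that its points \emph{split into $\cG$ within $\cO$}.

If $\cG$ and $\cO$ are open, so is each $\cL_k$. Indeed, an admissible segment through $(p,T)$ can be deformed into one through any nearby state $(p',T')$. For type (I) we translate it. For type (II) we write $T'=MTM^{T}$ with $M$ close to the identity, and we use $M^{-T}\xi$ and $MBM^T$.

\subsection{Splitting of a strict state}

Let $z$ be strict. Since $R$ is positive definite and trace-free, there is an orthonormal basis of $\nu^\perp$ in which
\begin{equation}\label{diag}
R=\rho\,e_0\otimes e_0+\sum_{i=1}^nr_i\,e_i\otimes e_i,\qquad r_i>0,\quad\rho=\sum_{i=1}^n r_i .
\end{equation}
The time-like vector $e_0$ is unique up to sign and depends continuously on $z$. We call $(e_0,\ldots,e_n,\nu)$ a \emph{rest frame} of $z$. Set
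$$\theta=\frac{c-1}{\rho}\in(0,1),\qquad \gamma=\frac{(1-\theta)\min_ir_i}{2(c-1)},\qquad\rho^*=\rho+\frac{2n}{\gamma}.$$
Let $\cK(z)$ be the set of states which, in a rest frame of $z$, are graph states satisfying
$$|p|\le C_0\sqrt{\rho^*}(1+\rho^*),\quad L(p)\ge\frac1{1+2\rho^*},\quad|T-\eta^{-1}|\le C_0\rho^*,\quad T^{00}\le-1.$$
The norms are Euclidean, and $C_0$ is a large constant depending only on $n$.

The set $\cK(z)$ is compact, independent of the choice of rest frame, and upper semicontinuous in $z$. It contains both $z$ and the extremal state $(\nu,g^{-1})$. If the rest frames stay bounded, then
\begin{equation}\label{shrink}
\rho\to0\quad\text{and}\quad\frac{c-1}{\min_i r_i}\to0\qquad\text{imply}\qquad\operatorname{diam}\cK(z)\to0 .
\end{equation}

\begin{proposition}\label{split}
Let $z$ be strict and $\delta>0$. In a rest frame, $z$ splits within $\cK(z)$ into finitely many strict states $z'$ with $\operatorname{diam}\cK(z')<\delta$.
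\end{proposition}

\begin{proof}
In the first three steps we keep $p=0$, and we use segments of type (I), that is, singular increments of $T$.

\emph{Step 1: reduction to $c^2<1+\rho^2$.} With indices modulo $n$, let
$$\beta_i^0=\theta r_i,\qquad \alpha_i=(1-\theta)r_i-\gamma\beta^0_{i-1}.$$
Since $\beta^0_{i-1}\le c-1$, we have $\alpha_i>0$. To $\beta\in(0,\infty)^n$ we associate the diagonal state with
$$c(\beta)=1+\sum_i\beta_i,\qquad r_i(\beta)=\alpha_i+\beta_i+\gamma\beta_{i-1}.$$
For $\beta=\beta^0$ this is $z$. Because $n\ge2$, the diagonal entry $T^{ii}=c(\beta)-r_i(\beta)$ does not depend on $\beta_i$. So a change of one $\beta_i$ is admissible, and $z$ splits into the corners of the box
$$\prod_i[\delta_0,\beta_i^0+M],\qquad M=\frac2{\gamma^2+2\gamma},$$
where $\delta_0>0$ is small. On this box,
$$(1+\gamma)(c(\beta)-1)<\rho(\beta)\le\rho+n(1+\gamma)M\le\rho^*.$$
The first inequality gives $c(\beta)^2<1+\rho(\beta)^2$ whenever $c(\beta)-1\ge M$. This covers all corners except $(\delta_0,\ldots,\delta_0)$. There the same conclusion holds for small $\delta_0$, since $\rho(\beta)\ge\sum\alpha_i$.

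We now fix a corner and denote its parameters by $c,\rho,r_i$. Thus $0<s:=\sqrt{c^2-1}<\rho\le\rho^*(z)$. For small $\eps>0$ we put
$$\kappa=1+\eps,\qquad\sigma=1-\frac{2\eps}{n-1}.$$

\emph{Step 2: reduction to a plane.} We fix $c$ and $\rho$, and we move $(r_i)$ in the simplex
$$\sum_i r_i=\rho,\qquad r_i\ge\frac{2\eps c}{n-1}.$$
This leaves $T^{00}$ unchanged, so the state splits into the vertices. Up to a permutation, a vertex is $T=T_\parallel\oplus\sigma c\,I_{n-1}$, where, with $\ell_\pm=(e_0\pm e_1)/\sqrt2$,
$$T_\parallel=-\kappa\big[c(\ell_+\otimes\ell_-+\ell_-\otimes\ell_+)+k_+\ell_+\otimes\ell_++k_-\ell_-\otimes\ell_-\big]$$
and $k_+=k_-=(\rho-\eps c)/\kappa>s$.

\emph{Step 3.} We vary $k_\pm$ with fixed sum, in both directions, until $k_+k_-=s^2$. The increments have rank $2<d$. At the endpoints, $s^2/(2\rho)\le k_\pm\le2\rho$. Set $\omega=\sqrt{(c+1)/2}$ and
$$a=\omega\ell_++\frac{k_-}{2\omega}\ell_-,\qquad b=\omega\ell_-+\frac{k_+}{2\omega}\ell_+ .$$
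Then $T_\parallel=-\kappa(a\otimes b+b\otimes a)$, $|\det(a,b)|=1$, and
$$\eta(a,a)=-k_-,\qquad\eta(b,b)=-k_+,\qquad\eta(a,b)=-c.$$

\emph{Step 4: two families of waves.} For $t,t'\in[-1,1]$, let $p$ vanish on $e_2,\ldots,e_n$, and let
$$p(a)=\sqrt{k_-}\,t,\quad p(b)=\sqrt{k_+}\,t',\quad m=c-stt',\quad T=T_\parallel\oplus\sigma m\,I_{n-1}.$$
A change of $t$ alone, or of $t'$ alone, is a segment of type (II). We have
$$g(a,a)=-k_-(1-t^2),\qquad g(b,b)=-k_+(1-t'^2),\qquad g(a,b)=-m.$$
Since $|tt'|+\sqrt{(1-t^2)(1-t'^2)}\le1$, it follows that
$$L^2=m^2-s^2(1-t^2)(1-t'^2)\ge(c-s)^2\ge(1+2\rho)^{-2}.$$
Also $|a|+|b|\le C(1+\rho)$ and $|m-1|\le2\rho$, and in all steps $T^{00}=-c-\rho$. So all the states considered lie in $\cK(z)$, if $C_0$ is large and $\eps$ is small.

We split the state $t=t'=0$ into the four states $z'$ with
$$1-t^2=1-t'^2=2\eps(c+s)/s.$$
Let $c'=m/L$ and $s'=2\eps(c+s)/L$, so that $c'^2=1+s'^2$ and $s'\ge2\eps c'$. Let $e_0',e_1'$ be the $g$-unit vectors in the directions $a/\sqrt{k_-}\pm b/\sqrt{k_+}$. They are $g$-orthogonal, and they remain bounded as $\eps\to0$. A direct computation gives
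$$T/L=-\kappa(c'+s')\,e_0'\otimes e_0'+\kappa(c'-s')\,e_1'\otimes e_1'+\sigma c'I_{n-1}.$$
The trace is $dc'$, and the other parameters of $z'$ are
$$\rho'=\kappa s'+\eps c',\qquad r_1'=\kappa s'-\eps c'\ge\eps c',\qquad r_i'=\frac{2\eps c'}{n-1}\quad(i\ge2).$$
They are all comparable to $\eps$, while $0<c'-1=O(\eps^2)$. So $z'$ is strict, and \eqref{shrink} applies as $\eps\to0$.
\end{proof}

\section{Localization of the oscillations}

\subsection{Correction of the residual}

We use the classical representation of divergence-free tensors by stress functions. Let $S^{ikjl}$ be antisymmetric in $(i,k)$ and in $(j,l)$, and symmetric under the exchange of these pairs. An example, for symmetric matrices $K$ and $H$, is
$$(K\wedge H)^{ikjl}=K^{ij}H^{kl}+K^{kl}H^{ij}-K^{il}H^{jk}-K^{jk}H^{il}.$$
We denote $(\cD S)^{kl}=\partial_i\partial_jS^{ikjl}$ and $(S\cdot H)^{ij}=S^{ikjl}H_{kl}$. By these symmetries, $\cD S$ is symmetric and divergence-free, and
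\begin{equation}\label{key}
\cD S:D^2\phi=\dv\dv(S\cdot D^2\phi).
\end{equation}
Part (a) of the next lemma is the linear algebra behind the Beez--Killing rigidity theorem. Part (b) is a form of the Poincar\'e lemma.

\begin{lemma}\label{alg}
{\rm(a)} If $\rank H\ge3$, then $S\mapsto S\cdot H$ maps onto the symmetric matrices. Hence it has a right inverse $\mathcal S(H)$ depending smoothly on $H$.

{\rm(b)} If $T$ is smooth, symmetric and divergence-free on a ball centered at $0$, then $T=\cD((x\otimes x)\wedge\tilde T)$, where $\tilde T(x)=\int_0^1s^{d-2}(1-s)T(sx)\,ds$.
\end{lemma}

\begin{proof}
(a) If $K$ is orthogonal to the range, then $K\wedge H=0$. We may take $H$ diagonal, with entries $H_i$, three of which are nonzero. For $k\notin\{i,j\}$ we get, without summation,
$$K_{ij}H_k+K_{kk}H_i\delta_{ij}=0.$$
So $K$ is diagonal. The three ratios $K_{ii}/H_i$ are pairwise opposite, hence zero, and then $K=0$. The solution of least norm defines $\mathcal S(H)$.

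(b) The tensor $\tilde T$ is divergence-free. With $E=x\cdot\nabla+d$, the four terms of $\cD((x\otimes x)\wedge\tilde T)$ add up to $[E(E+1)+2-2(E+1)]\tilde T=E(E-1)\tilde T=T$.
\end{proof}

In the next lemmas we perturb a balanced pair while keeping $\dv T=0$. We then have to remove the \emph{residual} $T:D^2\phi$.

\begin{lemma}\label{shell}
Let $(\phi',T')$ be smooth, with $\dv T'=0$, and equal to a balanced pair $(\phi,T)$ outside a compact subset of a ball. Suppose that $f=T':D^2\phi'$ has compact support in an open spherical shell $Z$, and that $\phi'$ is regular on $\overline Z$. Then there is $E\in C_c^\infty(Z)$ such that $(\phi',T'+E)$ is balanced and
$$\|E\|_{C^0}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^1}^{1/2}.$$
The constant depends only on $Z$ and on $\|\mathcal S(D^2\phi')\|_{C^2(Z)}$.
\end{lemma}

\begin{proof}
We recall Bogovski\u\i's theorem \cite[Section III.3]{Ga}. On a bounded connected Lipschitz domain, the divergence has a linear right inverse which maps $C_c^\infty$ functions of mean zero to $C_c^\infty$ fields, and is bounded from the $W^{k,q}$ norm to the $W^{k+1,q}$ norm for $k\ge0$ and $1<q<\infty$.

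Since $f=\dv\dv(\phi'T'-\phi T)$, the function $f$ is orthogonal to affine functions. So we can apply this theorem twice and symmetrize. We obtain $f=\dv\dv F$ with $F\in C_c^\infty(Z)$ and $\|F\|_{W^{k+2,2d}}\le C\|f\|_{C^k}$ for $k=0,1$. By the Gagliardo--Nirenberg inequality, $\|F\|_{C^2}^2\le C\|f\|_{C^0}\|f\|_{C^1}$. We take $E=-\cD(\mathcal S(D^2\phi')F)$ and use \eqref{key}.
\end{proof}

\begin{lemma}\label{freeze}
Let $T:A=0$, $\rank A\ge3$ and $0<\eps<1$. There is $\delta>0$ with the following property. Let $(\phi,U)$ be balanced near $x_0$, and let $T:A'=0$. Assume that
$$|D^2\phi(x_0)-A|+|U(x_0)-T|+|A'-A|<\delta.$$
Then, for all small $r$, there is a modification in the ball $\B_r(x_0)$ whose Hessian and stress are $\eps$-close to $(A,T)$ in this ball, and equal to $(A',T)$ in $\B_{(1-\eps)r}(x_0)$.
\end{lemma}

\begin{proof}
We subtract the affine part of $\phi$ at $x_0$, and we consider $\phi_r=r^{-2}\phi(x_0+rx)$ and $U_r=U(x_0+rx)$ on $\B_1$. Let $Q=\frac12A'x\cdot x$. For small $r$, both $\phi_r-Q$ and $U_r-T$ are $O(\delta)$ in $C^4$. By Lemma \ref{alg}(b), $U_r-T=\cD S$ with $S=O(\delta)$ in $C^4$.

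Let $\zeta$ vanish near $\overline\B_{1-\eps}$ and equal $1$ near $\partial\B_1$. The pair $(Q+\zeta(\phi_r-Q),\,T+\cD(\zeta S))$ has a residual which is supported in the shell and is $O(\delta)$ in $C^1$. Lemma \ref{shell} removes it by a stress of size $O(\delta)$. All constants depend only on $A$, $T$ and $\eps$.
\end{proof}

We now turn to rapid oscillations. We use linear coordinates $(u,v,y,y')$, with $y'\in\R^{d-3}$, and subscripts denote derivatives. We write $f=O_u(\lambda^k)$ if each derivative of $f$ containing $j\ge0$ differentiations in $u$ is $O(\lambda^{k+j})$ as $\lambda\to\infty$. The Airy stress of a function $\chi$ in the variables $(v,y)$ is the divergence-free tensor
$$\operatorname{Ai}_{vy}\chi=\chi_{yy}\,\partial_v\otimes\partial_v-\chi_{vy}(\partial_v\otimes\partial_y+\partial_y\otimes\partial_v)+\chi_{vv}\,\partial_y\otimes\partial_y .$$
We put $[\chi,\phi]_{vy}=\operatorname{Ai}_{vy}\chi:D^2\phi$.

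\begin{lemma}\label{corr}
Let $(\phi,T)$ be balanced and regular on a closed ball $\overline\B$. Assume that the Hessian of $\phi$ in $(v,y)$ is either constant and invertible, or given by $\phi_{yy}=0$, $\phi_{vy}=1$, $\phi_{vv}=k(v)$ with $k$ smooth and periodic. Let $(\phi_\lambda,T_\lambda)$ agree with $(\phi,T)$ outside a fixed compact subset of $\B$, and assume that
$$\dv T_\lambda=0,\qquad\phi_\lambda-\phi=O_u(\lambda^{-1}),\qquad T_\lambda:D^2\phi_\lambda=O_u(\lambda^{-1}).$$
Then, for large $\lambda$, there are modifications $(\phi_\lambda,T_\lambda+E_\lambda)$ of $(\phi,T)$ in $\B$, with $E_\lambda\to0$ uniformly.
\end{lemma}

\begin{proof}
We solve $[\chi,\phi_\lambda]_{vy}=-T_\lambda:D^2\phi_\lambda$ in the variables $(v,y)$, with $(u,y')$ as parameters. The operator $[\,\cdot\,,\phi]_{vy}$ is defined on the whole plane. It is either elliptic, or uniformly strictly hyperbolic with respect to a family of parallel lines. When $\phi_{vv}=k(v)$, we can take the lines $Mv+y=\text{const}$ with $M>\sup|k|$. The coefficients of $[\,\cdot\,,\phi_\lambda]_{vy}$ differ from these by compactly supported terms $O_u(\lambda^{-1})$.

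In the elliptic case we solve the Dirichlet problem on a large fixed disc. In the hyperbolic case we solve the Cauchy problem with zero data on a distant line. The solution is smooth in all variables. By the Schauder or the energy estimates, $\chi$ and its derivatives in $(v,y)$ are $O(\lambda^{-1})$ on $\B$. Differentiating the equation once in a parameter, we see that their first derivatives in $(u,y')$ are $O(1)$.

Take a smaller concentric ball $\B'$ containing the compact set, and $\zeta\in C_c^\infty(\B)$ equal to $1$ near $\overline{\B'}$. The residual of $(\phi_\lambda,T_\lambda+\operatorname{Ai}_{vy}(\zeta\chi))$ is supported in $\B\setminus\overline{\B'}$, where $\phi_\lambda=\phi$. It is $O(\lambda^{-1})$ in $C^0$ and $O(1)$ in $C^1$. Lemma \ref{shell} removes it by a stress of size $O(\lambda^{-1/2})$.
\end{proof}

\subsection{Oscillations of the stress and of the slope}

If $T:A=0$ and $\rank A\ge3$, the \emph{model} $(p,T,A)$ is the balanced pair $(p\cdot x+\frac12Ax\cdot x,\,T)$. In this subsection, $h$ is a given smooth periodic function of mean zero, and $h_1,h_2$ are periodic with $h_2'=h_1$ and $h_1'=h$. We take $u=\xi\cdot x$. For a smooth symmetric field $C$ with $C\xi=0$, let
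$$W_\lambda[C]=\cD\big(\lambda^{-2}h_2(\lambda u)\,(\partial_u\otimes\partial_u)\wedge C\big).$$
For indices $i,j\ne u$, we have
\begin{equation}\label{W}
W_\lambda^{ij}=h(\lambda u)C^{ij}+O_u(\lambda^{-1}),\qquad W_\lambda^{ui}=O_u(\lambda^{-1}),\qquad W_\lambda^{uu}=O_u(\lambda^{-2}).
\end{equation}

We shall also use the following remark. If $\phi$ is regular everywhere and $w$ is smooth, then for almost every $\vartheta\in\R$ the function $\phi+\vartheta w$ is regular almost everywhere. Indeed, at each point, the sum of the squares of the $3\times3$ minors of its Hessian is a nonzero polynomial in $\vartheta$, and Fubini's theorem applies.

\begin{lemma}\label{stress}
Consider a model $(p,T,A)$ on a ball $\B$, and let $\beta\in C_c^\infty(\B)$ and $\eps>0$. Let $\xi\neq0$, $B$ and $t\in\R$ satisfy
$$B\xi=0,\qquad B:A+t\,T(\xi,\xi)=0,\qquad\rank A|_{\ker\xi}\ge2.$$
For all large integers $\lambda$, there is a modification $(\phi',T')$, regular almost everywhere, which changes the gradient by less than $\eps$ and satisfies
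$$\big|(D^2\phi',T')-(A,T)-\beta h(\lambda u)(t\,\xi\otimes\xi,B)\big|<\eps .$$
\end{lemma}

\begin{proof}
We choose the $(v,y)$-plane in $\ker\xi$ so that $A$ is nondegenerate on it. We add $t\lambda^{-2}\beta h_2(\lambda u)$ to the function and $W_\lambda[\beta B]$ to the stress. By \eqref{W}, the residual is
$$\beta h(\lambda u)\big(B:A+tT(\xi,\xi)\big)+O_u(\lambda^{-1})=O_u(\lambda^{-1}),$$
so Lemma \ref{corr} applies. To obtain regularity almost everywhere, we first replace $h$ by $\vartheta h$, with $\vartheta$ close to $1$ and chosen by the above remark for all integers $\lambda$ at once.
\end{proof}

Now let $T$ have signature $(-,+,\ldots,+)$, and let $T(\xi,\xi)=0$ with $\xi\ne0$. We choose the coordinates so that
$$T:D^2=\Box:=2\partial_u\partial_v+\partial_y^2+\Delta_{y'} .$$
We put $Q=\frac12u^2+vy$ and $A^*=D^2Q$. Then $T:A^*=0$ and $\rank A^*=3$. The auxiliary wave is given by the following lemma, which is proved in Appendix A.

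\begin{lemma}\label{pump}
Let $\B'\Subset\B$ be balls. There are $C,\alpha_0>0$ such that, for $0<\alpha<\alpha_0$ and all $\mu\ge1$, the pair $(Q,T)$ has an everywhere regular modification $(\phi_1,T_1)$ in $\B$ with
$$|\nabla\phi_1-\nabla Q|+|T_1-T|\le C\alpha,\qquad(\phi_1,T_1)=\Big(Q+\frac\alpha\mu\sin\mu v,\;T\Big)\ \text{ on }\overline{\B'} .$$
\end{lemma}

The next lemma is the main step of the construction. The amplitude of $h$ is arbitrary in it.

\begin{lemma}\label{wave}
Let $T,\xi,A^*$ be as above, let $B\xi=0$ and let $\eps>0$. There is $r_0>0$ such that the following holds for all $r<r_0$, all $p$, and all $\beta\in C_c^\infty(\B_r)$ with $0\le\beta\le1$. For all large integers $\lambda$, the model $(p,T,A^*)$ has a modification $(\phi',T')$ in $\B_r$, regular almost everywhere, with
$$\big|(\nabla\phi',T')-(p,T)-\beta h(\lambda u)(\xi,B)\big|<\eps\quad\text{in }\B_r.$$
\end{lemma}

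\begin{proof}
We may take $p=0$. We apply Lemma \ref{pump} with a ball $\B'\Subset\B_r$ containing the support of $\beta$, and we then work in $\B'$. There $D^2\phi_1=A^*-\alpha\mu\sin(\mu v)\,dv\otimes dv$. Set
$$\omega(v)=-\tfrac12(B:A^*)v+\tfrac12\alpha B^{vv}(1-\cos\mu v),\qquad\Phi(x)=\Big(u,\;v-\frac{\sin2\mu v}{2\mu},\;y,\;y'\Big),$$
$$b=e^\omega\,\beta\circ\Phi,\qquad C=bB+\frac{4e^\omega\sin\mu v}{\alpha\mu}\,(\beta_v\circ\Phi)\;\partial_v\otimes\partial_v .$$
For large $\mu$, both $b$ and $C$ are supported in $\B'$, and $C\xi=0$. We have $2\omega'=-B:D^2\phi_1$, and the $v$-derivative of the second component of $\Phi$ is $2\sin^2\mu v$. Therefore
\begin{equation}\label{transport}
2b_v+C:D^2\phi_1=0 .
\end{equation}
Let $\phi_\lambda=\phi_1+\lambda^{-1}b\,h_1(\lambda u)$ and $T_\lambda=T+W_\lambda[C]$. For fixed $r,\alpha,\mu$, equations \eqref{W} and \eqref{transport} give
$$T_\lambda:D^2\phi_\lambda=h(\lambda u)\big(2b_v+C:D^2\phi_1\big)+O_u(\lambda^{-1})=O_u(\lambda^{-1}).$$
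So Lemma \ref{corr} applies to $(\phi_1,T)$ on $\B'$. The resulting modification satisfies
$$(\nabla\phi',T')=(\nabla\phi_1,T_1)+h(\lambda u)(b\,\xi,C)+o(1)\qquad(\lambda\to\infty).$$

We have $\nabla Q=O(r)$ and $\omega=O(r+\alpha)$, uniformly in $\mu$. As $\mu\to\infty$, $\beta\circ\Phi\to\beta$ and $C-bB\to0$ uniformly. The estimate follows by choosing, in this order, $r$ small, $\alpha$ small, $\mu$ large and $\lambda$ large. Regularity almost everywhere is obtained as in Lemma \ref{stress}, since $\phi_1$ is regular everywhere.
\end{proof}

\subsection{Realization of a splitting}

Let $\cG\subset\cO$ be open sets of graph states, with $T\ne0$ on $\cO$. A balanced pair is called \emph{good} if it is regular almost everywhere and its states $(\nabla\phi,T)$ lie in $\cO$.

\begin{proposition}\label{real}
Consider a good pair on a bounded open set, with states in $\cL(\cG,\cO)$. For every $\eps>0$, it has a good modification whose states lie in $\cG$ outside a set of measure less than $\eps$.
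\end{proposition}

\begin{proof}
A \emph{jet} is a triple $(p,T,A)$ with $(p,T)\in\cO$, $T:A=0$ and $\rank A\ge3$. A good pair has the jet $(\nabla\phi,T,D^2\phi)$ at almost every point.

We call a jet \emph{reducible} if, for each $\eps>0$, it has a neighborhood $\mathcal N_\eps$ with the following property: every balanced pair on a ball, with $(\nabla\phi,T,D^2\phi)\in\mathcal N_\eps$ everywhere, has a good modification whose states lie in $\cG$ outside a fraction $\eps$ of the ball. Jets with state in $\cG$ are reducible. Vitali's covering theorem, with finitely many balls retained, gives the following fact.

\smallskip
$(*)$ If a good pair on a bounded open set has reducible jets outside a set of measure less than $m$, then it has a good modification with states in $\cG$ outside a set of measure less than $m$.
\smallskip

So it suffices to prove that all jets with state in $\cL_k$ are reducible, for every $k$. We use this criterion.

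\smallskip
$(**)$ A jet $(p,T,A)$ is reducible if, for each $\eps>0$, there are $A'$ arbitrarily close to $A$, with $T:A'=0$, such that the following holds. For all $p'$ near $p$ and all small $r$, the model $(p',T,A')$ on $\B_r$ has a good modification with states in $\cG$ outside a fraction $\eps$ of $\B_r$.
\smallskip

To prove $(**)$, take $\eps$ small, take $\delta$ from Lemma \ref{freeze}, and choose $|A'-A|<\delta/2$. Consider a pair whose jets are close enough to $(p,T,A)$. In every sufficiently small ball around any point, Lemma \ref{freeze} gives a good modification which is, up to a translation and a constant, such a model on the concentric ball of relative radius $1-\eps$. There we apply the hypothesis. By Vitali's theorem, we obtain states in $\cG$ outside a fraction $(d+2)\eps$. This proves $(**)$. In particular, for fixed $(p,T)$, the reducible jets form a relatively closed set.

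We argue by induction on $k$. Let $(p,T,A)$ be a jet whose state is interior to an admissible segment in $\cO$. We parametrize the segment by $s\in[s_-,s_+]$, with $s=0$ at $(p,T)$, and we assume that its endpoints are in the open set $\cL_k$. We choose $h$ of mean zero, with values in $[s_-,s_+]$, and equal to $s_-$ or $s_+$ on all but a small fraction of its period. We choose $0\le\beta\le1$, equal to $1$ on all but a small fraction of $\B_r$.

\emph{Type (I).} The conditions $T(\xi,\xi)\ne0$ and $\rank A|_{\ker\xi}\ge2$ hold for $\xi$ outside a proper algebraic set. So we can arrange both by a small rotation of $(\xi,B)$. We apply Lemma \ref{stress} with $t=-(B:A)/T(\xi,\xi)$ to the model $(p',T,A)$. For $p'$ near $p$ and small $r$, we get a good pair whose states lie in $\cL_k$ on all but a small fraction of $\B_r$. By the induction hypothesis, $(*)$ and $(**)$, the jet is reducible.

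\emph{Type (II).} The same argument, with Lemma \ref{wave}, shows that $(p,T,A^*)$ is reducible. It remains to pass from $A^*$ to an arbitrary Hessian.

Let $\zeta\neq0$ satisfy $T(\zeta,\zeta)=0$, and let $(p,T,A_1)$ be a jet with $\rank A_1|_{\ker\zeta}\ge2$. We claim that it is reducible if $(p,T,A_1+t\,\zeta\otimes\zeta)$ is a reducible jet for some $t$. Indeed, apply Lemma \ref{stress} with the covector $\zeta$, with $B=0$, and with a profile of mean zero equal to $1$ on most of its period. All states remain close to $(p,T)$. On an open set filling most of the ball, the jets lie in the neighborhood $\mathcal N_\eps$ of the reducible jet. We modify the pair in disjoint balls filling most of this set, and we conclude by $(**)$.

We have $\rank A^*|_{\ker\zeta}\ge2$ for $\zeta=du$, hence for all nearby $\zeta$. Since $d\ge3$, a quadratic form vanishing on an open piece of the null cone of $T$ is a multiple of $T$. So there are null covectors $\zeta_1,\ldots,\zeta_I$ near $du$ such that the matrices $\zeta_i\otimes\zeta_i$ form a basis of $\{A:\ T:A=0\}$. Put
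$$A_j=A^*+\sum_{i\le j}t_i\,\zeta_i\otimes\zeta_i,\qquad1\le j\le I.$$
The conditions $\rank A_j\ge3$ and $\rank A_j|_{\ker\zeta_j}\ge2$ hold when all $t_i$ vanish. Hence they hold for $(t_i)$ outside a proper algebraic set. For such $(t_i)$, the claim shows successively that all the jets $(p,T,A_j)$ are reducible. The matrices $A_I$ so obtained are dense in $\{A:\ T:A=0\}$, and closedness completes the induction.
\end{proof}

\section{Construction of the weak solutions}

\subsection{The case of a graph}

\begin{proposition}\label{graph}
Let $(\phi,T)$ be a balanced pair on a bounded open set $\Omega$, regular almost everywhere, with strict states $z(x)$. Assume that all the sets $\cK(z(x))$ lie in an open set $\cO$ whose closure is a compact set of graph states. Then there are infinitely many distinct weak solutions $\phi_k$ such that
$$\phi_k\to\phi\ \text{ uniformly},\qquad\cT(\nabla\phi_k)\rightharpoonup T.$$
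Each $(\nabla\phi_k,\cT(\nabla\phi_k))$ is an almost everywhere limit of the states, lying in $\cO$, of modifications of $(\phi,T)$ in $\Omega$.
\end{proposition}

\begin{proof}
We remove from $\cO$ the states with $T=0$, which belong to no $\cK(z)$. The set $\cO^*$ of strict states $z$ with $\cK(z)\subset\cO$ is open. So are
$$\mathcal V=\cL(\cO^*,\cO),\qquad\cG_\delta=\{(p,T)\in\cO^*:\ |T-\cT(p)|<\delta\}.$$
By Proposition \ref{split} and Lemma \ref{cov}, we have $\cO^*\subset\cL(\cG_\delta,\cO)$ for every $\delta>0$. Hence $\mathcal V=\cL(\cG_\delta,\cO)$. All segments used to form this set lie in it, so that
\begin{equation}\label{self}
\mathcal V=\cL(\cG_\delta,\mathcal V).
\end{equation}

Let $Y_0$ be the set of fields $(\nabla\phi',T')$ with values in $\mathcal V$, where $(\phi',T')$ is a modification of $(\phi,T)$ in $\Omega$ which is regular almost everywhere. Let $Y$ be its weak closure in $L^2(\Omega)$. This is a compact metrizable space containing $(\nabla\phi,T)$.

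Given an element of $Y_0$, we fill most of $\Omega$ with finitely many small disjoint balls. In each of them we apply Proposition \ref{real}, using \eqref{self}. The change of the state is bounded. It has mean zero on each ball, because it consists of a gradient and of a divergence-free tensor with compact support. Letting the radii and $\delta$ tend to $0$, we see that every element of $Y_0$, and hence of $Y$, is a weak limit of elements of $Y_0$ for which $T'-\cT(\nabla\phi')\to0$ in measure.

The $L^2$ norm is lower semicontinuous on $Y$. By Baire's theorem, its points of continuity are dense. At such a point the above convergence is strong. So we can pass to the limit in \eqref{pair} and in the constraint, and the point has the form $(\nabla\psi,\cT(\nabla\psi))$ for a weak solution $\psi$.

We take a sequence of such points converging to $(\nabla\phi,T)$. The functions $\phi_k-\phi$, extended by zero, are uniformly Lipschitz, so they tend to $0$ uniformly. Infinitely many $\phi_k$ are distinct, since $T\ne\cT(\nabla\phi)$.
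\end{proof}

These solutions can be glued. Let $V$ be a smooth ambient covector field and $X'=(x,\phi')$. For a balanced pair, $T'^{ij}\partial_jX'^M\partial_i(V_M\circ X')$ is a divergence, so its integral over $\Omega$ is unchanged by modifications. In the limit,
\begin{equation}\label{glue}
\int_{\operatorname{graph}\phi_k}g_k^{-1}:DV\,d\mathcal A_k=\int_{\operatorname{graph}\phi}\tau:DV\,d\mathcal A .
\end{equation}
Consequently, if we apply Proposition \ref{graph} on each member of a locally finite family of disjoint open sets covering almost all of a hypersurface satisfying \eqref{bal}, the result is a weak solution. Different Lorentz coordinates may be used in different members.

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $y\in\Sigma$. We use coordinates given by a rest frame of $z(y)$. Then $\cK(z(y))$ is a compact set of graph states, and we fix a relatively compact neighborhood $\cO$ of it. By upper semicontinuity, Proposition \ref{graph} applies, with this $\cO$, on each open subset $\Omega$ of a small neighborhood of $y$.

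Let $\pi$ be the normal projection onto $\Sigma$, followed by the projection onto $\R^d$. Then $D\pi(y)=(I,0)$, and $\nabla\phi_k$ is bounded in terms of $\cO$. So, if the neighborhood is small and $k$ is large, the map $x\mapsto\pi(x,\phi_k(x))-x$, which vanishes outside $\Omega$, has Lipschitz constant at most $1/2$. Thus the graph of $\phi_k$ is a normal graph over the same piece of $\Sigma$, with uniform bounds.

We choose a locally finite family of disjoint pieces of this kind, covering $\Sigma$ up to a null set. On each piece we take solutions lying in a fixed tubular neighborhood of $\Sigma$, and we glue them by \eqref{glue}. This gives the required sequence $X_k$.
\end{proof}

\section{Consequences}

\subsection{Absence of an equation for the limits}

For every symmetric $T$, there is an invertible symmetric $A$ with $T:A=0$. Indeed, in a basis where $T$ is diagonal, we can take $A_{ij}=1-\delta_{ij}$.

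\begin{proposition}\label{flat}
If $\Sigma$ is a bounded open subset of a time-like hyperplane, and $\tau$ is a constant tangent tensor satisfying \eqref{strict}, then $(\Sigma,\tau)$ is a weak limit.
\end{proposition}

\begin{proof}
In a rest frame, take $T=\tau$ and $A$ as above. Proposition \ref{graph} applies to $(\delta Ax\cdot x,T)$ for all small $\delta>0$, with the same set $\cO$. We let $\delta\to0$ and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noeq}]
In the first case, we perturb and rescale $\ell\otimes\ell$ to get a trace-free $R_1>0$ at $y$ with $R_1:\II=\tr\II$. For $c>1$ close to $1$, the tensor $\tau_0=c(g^{-1}-R_1)$ is strict and $\tau_0:\II=0$. We write $\Sigma$ as a graph $\phi$ over its tangent plane at $y=0$. Let $Q$ be the second order Taylor polynomial of $\phi$, and set
$$T=\tau_0-\cD\big(\mathcal S(D^2\phi)[(\phi-Q)\tau_0]\big).$$
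By \eqref{key}, $T:D^2\phi=\tau_0:D^2Q=0$. Also $T(0)=\tau_0$, so the states are strict near $y$. Theorem \ref{main}(ii) applies.

In the second case, the hypothesis persists near $y$. By \eqref{diag}, a trace-free $R>0$ is a sum of squares of null vectors. Hence $(\tr\II)(R:\II)\le0$, and this extends to trace-free $R\ge0$ by continuity. But for a weak limit, \eqref{bal} and \eqref{hull} give $(\tr\II)(R:\II)=c(\tr\II)^2>0$ almost everywhere near $y$.
\end{proof}

\subsection{Non-uniqueness}

\begin{proof}[Proof of Theorem \ref{nonu}]
We construct a strict balanced pair close to $\bar\phi$. Bars denote the quantities attached to $\bar\phi$, and $\bar T=\cT(\nabla\bar\phi)$.

There is a smooth tensor $R_0>0$ which is trace-free and divergence-free for $\bar g$. We can take the stress tensor of a solution of the massless Vlasov equation whose initial density is smooth, nonnegative, compactly supported away from zero momentum, and positive somewhere on each future null ray. The null geodesic flow preserves these properties on the compact slab.

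Let $E^M(\phi)$ denote the left-hand side of \eqref{NG}. It is a normal vector for every smooth time-like graph, so $E^i=-\eta^{ij}(\partial_j\phi)E^d$. The vector $G^M=\partial_i(\bar LR_0^{ij}\partial_j\bar X^M)$ is normal to $\bar X$, because $R_0$ is divergence-free. We solve the linear wave equation
$$DE^d(\bar\phi)\psi=\partial_i\big(\bar L^{-1}\bar g^{ij}\partial_j\psi\big)=G^d .$$
Since $E^d(\bar\phi)=0$, we then have $DE^M(\bar\phi)\psi=G^M$ for all $M$. This means that $T_1=D\cT(\nabla\bar\phi)\nabla\psi-\bar LR_0$ satisfies
$$\dv T_1=0,\qquad T_1:D^2\bar\phi+\bar T:D^2\psi=0.$$
For small $\delta>0$, put $T=(1+\delta^{3/2})(\bar T+\delta T_1)$. Let $\phi$ solve the linear wave equation $T:D^2\phi=0$ with the Cauchy data of $\bar\phi+\delta\psi$. Then $\phi=\bar\phi+\delta\psi+O(\delta^2)$ in $C^1$, and the states of $(\phi,T)$ satisfy
$$c=1+\delta^{3/2}+O(\delta^2),\qquad R=\delta R_0+O(\delta^2).$$
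They are strict and have bounded rest frames. By \eqref{shrink}, the sets $\cK(z(x))$ shrink uniformly to the states of $\bar\phi$ as $\delta\to0$.

We next make $\phi$ regular almost everywhere. At any point $x$, any matrix $A$ with $T(x):A=0$ is the Hessian of a solution of $T:D^2\omega=0$ on the slab, as we see by prescribing Cauchy data on the slice through $x$. By compactness, there are finitely many solutions $\omega_i$ such that, at each point, one of them is regular. By the polynomial argument of Section 3.2, $\phi+\sum\vartheta_i\omega_i$ is regular almost everywhere for almost all $(\vartheta_i)$. We take $(\vartheta_i)$ small.

We now divide the slab, up to a null set, into small boxes which do not meet $\{t=t_0\}$. In each box we apply Proposition \ref{graph}, with a set $\cO$ of small diameter. We fix one solution in each box below $t_0$, and we vary the solutions in the other boxes. By \eqref{glue}, this proves the first assertion.

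If $\bar\phi=0$, we take
$$T=(1+\delta^{3/2})\big(\eta^{-1}-\delta\operatorname{diag}(n,1,\ldots,1)\big),\qquad\phi=\delta^2\sum_{k=1}^3\sin(\xi_k\cdot x),$$
where the $\xi_k$ are linearly independent, null for $T$, and compatible with the spatial periods. This pair is global and regular almost everywhere, and the same argument applies with uniform bounds.
\end{proof}

\subsection{Closed membranes}

\begin{proof}[Proof of Theorem \ref{eternal}]
Let $r(s)=1+\delta\sin s$ and $t'(s)=\sqrt{1+r'^2}$. Let $\Sigma$ be the set of points $(t(s),r(s)\omega)$ with $\omega\in\mathbb S^n$. Its second fundamental form has rank $n+1$ wherever $r''\ne0$. Take
$$\tau=-U\,\partial_s\otimes\partial_s+\theta\,r^{-2}g_{\mathbb S^n}^{-1},\qquad U=\frac{2d}{r^nt'},\qquad\theta=-\frac{(r^nUr')'}{n\,r^{n-1}} .$$
Equations \eqref{bal} read $(r^nUt')'=0$ and $(r^nUr')'+n\theta r^{n-1}=0$, so they hold. For $\delta=0$ we have $c=r_i=2$ and $\rho=2n$. Hence $\tau$ is strict for small $\delta>0$. We perform the construction of Section 4.2 on one period and repeat it periodically. The resulting weak solutions are normal graphs of small height over $\Sigma$. Their Lipschitz bounds are uniform for small $\delta$, so they are also normal graphs over $\R\times\mathbb S^n$.
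\end{proof}

\appendix
\section{The auxiliary wave}

We prove Lemma \ref{pump}. Here $O_v(\alpha\mu^k)$ means that each derivative containing $j$ differentiations in $v$ is bounded by $C\alpha\mu^{k+j}$, uniformly for small $\alpha$ and $\mu\ge1$. Let $a=\alpha a_0$, where $a_0\in C_c^\infty(\B)$ equals $1$ near $\overline{\B'}$. Set $\psi=-\mu^{-3}a\sin\mu v$ and
\begin{align*}
w&=\psi_{vv}=\mu^{-1}a\sin\mu v+O_v(\alpha\mu^{-2}),\\
\chi&=-\Box\psi=2\mu^{-2}a_u\cos\mu v+\mu^{-3}(\Box a)\sin\mu v .
\end{align*}
We take $\phi_1=Q+w$. The function $\chi$ is supported in the support of $\nabla a$, and $\operatorname{Ai}_{uv}\chi=O(\alpha)$. Since $[\chi,Q]_{uv}=\chi_{vv}=-\Box w$, we have
$$(T+\operatorname{Ai}_{uv}\chi):D^2\phi_1=[\chi,w]_{uv}=\partial_v^2(\chi w_{uu})-2\partial_u\partial_v(\chi w_{uv})+\partial_u^2(\chi w_{vv}).$$
The largest of the three products is
$$\chi w_{vv}=-\mu^{-1}aa_u\sin2\mu v+O_v(\alpha\mu^{-2}).$$
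So we put $M=\frac14\mu^{-3}aa_u\sin2\mu v$, and we write the residual as $\dv\dv F$, where the only nonzero components of $F$ are
\begin{gather*}
F^{vv}=\chi w_{uu}+M_{uu}=O_v(\alpha\mu^{-3}),\qquad F^{uv}=F^{vu}=-\chi w_{uv}=O_v(\alpha\mu^{-2}),\\
F^{uu}=\chi w_{vv}-M_{vv}=O_v(\alpha\mu^{-2}).
\end{gather*}
They are supported in the support of $\nabla a$.

Let $H$ be the $3\times3$ Hessian of $\phi_1$ in $(u,v,y)$. We have
$$H=\begin{pmatrix}1+O_v(\alpha\mu^{-1})&O_v(\alpha)&O_v(\alpha\mu^{-1})\\ O_v(\alpha)&O_v(\alpha\mu)&1+O_v(\alpha)\\ O_v(\alpha\mu^{-1})&1+O_v(\alpha)&O_v(\alpha\mu^{-1})\end{pmatrix}.$$
The cofactor of the large entry is $O_v(\alpha\mu^{-1})$, so $\det H=-1+O_v(\alpha)$. Thus $\phi_1$ is regular everywhere for small $\alpha$, whatever $\mu$. All entries of $H^{-1}$ are $O_v(1)$, except the $yy$ entry, which is $O_v(\mu)$.

In three variables, $(K\wedge H^{-1})\cdot H=K+(K:H)H^{-1}$ for every symmetric $K$. Therefore
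$$S=F\wedge H^{-1}-\tfrac14(F:H)\,H^{-1}\wedge H^{-1},$$
extended by zero to the other indices, satisfies $S\cdot D^2\phi_1=F$.

We have $F:H=O_v(\alpha\mu^{-2})$. By Jacobi's identity for minors, each nonzero component of $H^{-1}\wedge H^{-1}$ is $\pm2/\det H$ times the complementary entry of $H$. For the components with indices $vkvl$, this entry is not $H_{vv}$. The same components of $F\wedge H^{-1}$ contain the $yy$ entry of $H^{-1}$ only multiplied by $F^{vv}$. It follows that
$$S^{vkvl}=O_v(\alpha\mu^{-2}),\qquad S^{ikjl}=O_v(\alpha\mu^{-1})\quad\text{for all indices}.$$
In $\partial_i\partial_jS^{ikjl}$, two differentiations in $v$ occur only for $i=j=v$. Hence $\cD S=O(\alpha)$.

By \eqref{key}, the stress $T_1=T+\operatorname{Ai}_{uv}\chi-\cD S$ makes $(\phi_1,T_1)$ balanced. It equals $T$ outside the support of $\nabla a$. Finally, $\nabla w=O(\alpha)$, and $w=\alpha\mu^{-1}\sin\mu v$ on $\overline{\B'}$. This proves the lemma. \qed

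\begin{thebibliography}{99}
\bibitem{BHNO} G. Bellettini, J. Hoppe, M. Novaga, G. Orlandi,
{\it Closure and convexity results for closed relativistic strings,} arXiv:1001.4410.
\bibitem{BNO} G. Bellettini, M. Novaga, G. Orlandi,
{\it Lorentzian varifolds and applications to closed relativistic strings,} arXiv:1106.3596.
\bibitem{Br1} Y. Brenier,
{\it Hydrodynamic structure of the augmented Born-Infeld equations,} Arch. Ration. Mech. Anal. 172 (2004) 65--91.
\bibitem{Br2} Y. Brenier,
{\it Non relativistic strings may be approximated by relativistic strings,} arXiv:math/0610148.
\bibitem{Ca} B. Carter,
{\it Integrable equation of state for noisy cosmic string,} Phys. Rev. D 41 (1990) 3869.
\bibitem{DS1} C. De Lellis, L. Sz\'ekelyhidi Jr.,
{\it The Euler equations as a differential inclusion,} Ann. of Math. 170 (2009) 1417--1436.
\bibitem{DS2} C. De Lellis, L. Sz\'ekelyhidi Jr.,
{\it On admissibility criteria for weak solutions of the Euler equations,} Arch. Ration. Mech. Anal. 195 (2010) 225--260.
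\bibitem{Du} X. Duan,
{\it Hyperbolicity of the time-like extremal surfaces in Minkowski spaces,} arXiv preprint, 2017.
\bibitem{FLS} D. Faraco, S. Lindberg, L. Sz\'ekelyhidi Jr.,
{\it Bounded solutions of ideal MHD with compact support in space-time,} Arch. Ration. Mech. Anal. 239 (2021) 51--93.
\bibitem{Ga} G. P. Galdi,
{\it An introduction to the mathematical theory of the Navier-Stokes equations. Steady-state problems,} 2nd ed., Springer, New York, 2011.
\bibitem{Ki} B. Kirchheim,
{\it Rigidity and geometry of microstructures,} Lecture Note 16, Max Planck Institute for Mathematics in the Sciences, Leipzig, 2003.
\bibitem{MQ} S. Mao, P. Qu,
{\it Non-uniqueness for the nonlinear dynamical Lam\'e system,} arXiv:2502.07385.
\bibitem{MP} S. M\"uller, M. Palombaro,
{\it On a differential inclusion related to the Born-Infeld equations,} arXiv:1201.4244.
\bibitem{MS} S. M\"uller, V. \v Sver\'ak,
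{\it Convex integration with constraints and applications to phase transitions and partial differential equations,} J. Eur. Math. Soc. 1 (1999) 393--422.
\bibitem{Ne} J. C. Neu,
{\it Kinks and the minimal surface equation in Minkowski space,} Phys. D 43 (1990) 421--434.
\bibitem{NT} L. Nguyen, G. Tian,
{\it On smoothness of timelike maximal cylinders in three-dimensional vacuum spacetimes,} Classical Quantum Gravity 30 (2013) 165010.
\bibitem{Vi} A. Vilenkin,
{\it Effect of small-scale structure on the dynamics of cosmic strings,} Phys. Rev. D 41 (1990) 3038.
\end{thebibliography}

\end{document}
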